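\documentclass[12pt,a4paper]{article}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\def\Qed{\hfill$\Box$\par\bigskip}
\def\m{\mathbb}
\def\mc{\mathcal}
\def\eps{\varepsilon}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ch}{ch}

\begin{document}
\title{Surfaces with $K^2<4\chi$ in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider smooth minimal surfaces $S$ of general type over an algebraically closed field of characteristic $p>0$.
For each $g\geq 2$ we find a constant $b_g$, independent of $p$, such that $S$ is fibred in curves of arithmetic genus $\leq g$ whenever
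$K_S^2\leq\frac{4g}{g+1}\chi(\mc O_S)-b_g$. The slope $\frac{4g}{g+1}$ is optimal.
We deduce that if $K_S^2<4\chi(\mc O_S)$, then the \'etale fundamental group of $S$ is finite or has an open subgroup which is the fundamental group of a curve.
Thus two conjectures of Reid hold in every positive characteristic.
\end{abstract}

\section{Introduction}

This paper is about two conjectures of Reid. The first one \cite[(0.0)]{Re2} asks for rational numbers $a_2<a_3<\cdots$ tending to $4$, and constants $b_g$, such that every minimal surface of general type with $K^2\leq a_g\chi-b_g$ has a pencil of curves of genus $\leq g$.
The second one \cite[Conj. 4]{Re1} says that if $K^2<4\chi$, then the algebraic fundamental group is finite or commensurable with that of a curve.
Over $\m C$, Horikawa \cite{Ho} and Reid \cite{Re1} treated the region $K^2<3\chi$, and Xiao \cite{Xi2} proved the first conjecture for hyperelliptic surfaces, with $a_g=4g/(g+1)$.
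For complex surfaces with an irregular \'etale cover, the second conjecture follows from Pardini's proof \cite{Pa} of the Severi inequality (see \cite{MP}).

In positive characteristic, Liedtke \cite{Li} described the surfaces on the Noether lines, Yuan and Zhang \cite{YZ} proved the Severi inequality, and Gu, Sun and Zhou \cite{GSZ} proved slope inequalities for a given fibration.
These results produce no fibration on a surface with trivial Albanese variety and $K^2/\chi$ close to $4$.
Moreover several of the usual tools are lost. Kodaira vanishing, Bogomolov's inequality and the uniform position principle can fail, and so can the differentiation argument which turns a small Seshadri constant into a fibration (cf. \cite{Na}).

Here we prove both conjectures in every characteristic $p>0$, including $p=2$. No liftability or separability is assumed, and the constants do not depend on $p$.

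We obtain the first conjecture with the optimal slopes $a_g=4g/(g+1)$ (Theorem \ref{thm1}).

The main step is to show that if $K^2\leq(4-\eps)\chi$ and $\chi$ is large, then through each point of the surface there is a canonical curve whose multiplicity at that point is at least a fixed fraction of $\chi$. The fibres are found among the components of these curves (Proposition \ref{thm2}).

The second conjecture follows, for the whole \'etale fundamental group, covers of degree divisible by $p$ included (Theorem \ref{thm3}).

Section \ref{MR} contains the precise statements.
In Section \ref{CA} we attach a number $\beta$ to each quadric through the canonical image, and prove that $4\chi-K^2\leq 16\beta$.
The idea of studying these quadrics is Reid's \cite{Re2}, and the vector bundles we use come from the standard Clifford matrix factorizations (\cite{BEH}, \cite{Ad}).
There is an analogy with the Charney--Davis inequality (see \cite{RW}), in which $\beta$ plays the role of the first $\ell^2$-Betti number in the work of Davis and Okun \cite{DO}.
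Section \ref{CQ} is combinatorial: for monomials in two variables, we show that any graded space of quadratic relations of moderate codimension contains a quadric with small $\beta$.
In Section \ref{BG} we degenerate the canonical system to monomials, as in the theory of Okounkov bodies, and we construct the fibration.
These pieces are put together in Section \ref{PT}.

\bigskip
\noindent{\bf Notation}

The ground field $\Bbbk$ is algebraically closed of characteristic $p>0$.
(The arguments are also valid in characteristic zero.)
Throughout, $S$ is a smooth projective minimal surface of general type, so that $K=K_S$ is nef and big.
We write $\chi=\chi(\mc O_S)$ and $p_g=h^0(K)$; thus $p_g\geq\chi-1$.
A {\em canonical curve} is a member of $|K|$.
A {\em fibration} is a morphism $f:S\to B$ onto a smooth curve with $f_*\mc O_S=\mc O_B$.
Its general fibre is integral \cite[Cor. 7.3]{Ba} but may be singular, and the {\em genus} of $f$ is the arithmetic genus of this fibre.
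By $\pi_1$ we mean the \'etale fundamental group. \'Etale covers are finite and connected.

\section{Main results}\label{MR}

\begin{theorem}\label{thm1}
For each integer $g\geq 2$ there is a constant $b_g$, independent of $\Bbbk$, such that every minimal smooth surface of general type $S$ with
$$K_S^2\leq\frac{4g}{g+1}\,\chi(\mc O_S)-b_g$$
has a fibration of genus $\leq g$.
\end{theorem}

The fibration is provided by the next result.

\begin{proposition}\label{thm2}
For each $\eps>0$ there is a positive integer $n$, independent of $\Bbbk$, with the following property.
If $K_S^2\leq(4-\eps)\chi(\mc O_S)$ and $\chi(\mc O_S)\geq 10^6n^6$, then:
\begin{description}
\item[a)] for every $x\in S$ there is a canonical curve of multiplicity $\geq\chi(\mc O_S)/n$ at $x$;
\item[b)] $S$ has a fibration of genus $\leq 40n^2+1$, and every integral curve $\Gamma\subset S$ with $\Gamma^2\geq 0$ and $K_S\Gamma\leq 80n^2$ is contained in one of its fibres.
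\end{description}
\end{proposition}

Applying this to the \'etale covers of a surface, we get:

\begin{theorem}\label{thm3}
Let $S$ be a minimal smooth surface of general type with $K_S^2<4\chi(\mc O_S)$.
\begin{description}
\item[a)] If $\pi_1(S)$ is infinite, there are a Galois \'etale cover $Y\to S$ and a fibration $Y\to B$, with $g(B)\geq 1$, such that $\pi_1(Y)\to\pi_1(B)$ is an isomorphism.
\item[b)] For each $\eps>0$ there is a constant $c$, depending only on $\eps$, such that if $K_S^2\leq(4-\eps)\chi(\mc O_S)$ and $S$ has no fibration of genus $\leq c$, then $|\pi_1(S)|\cdot\chi(\mc O_S)\leq c$.
\end{description}
\end{theorem}

\begin{remark}
The slope in Theorem \ref{thm1} cannot be increased.
For $p\neq 2$, a double cover of $\m P^1\times\m P^1$ branched on a smooth curve of bidegree $(2g+4,2m)$ has a fibration of genus $g+1$, and $K^2=\frac{4g}{g+1}(\chi-g-2)$.
For large $m$ it has no fibration of genus $\leq g$, by the Hodge index theorem.

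Theorem \ref{thm3}, a) implies that the Albanese image of $S$ has dimension $\leq 1$, which is the Severi inequality of \cite{YZ}.
It fails on the line $K^2=4\chi$, which contains double covers of abelian surfaces.

We do not compute the constants $b_g$ and $c$.
\end{remark}

\section{Clifford algebras}\label{CA}

Let $A$ be a finite set and let $Q$ be a quadratic form, possibly degenerate, in variables $x_a$, $a\in A$.
The Clifford algebra $\Cl(Q)$ is generated by elements $e_a$, $a\in A$, with the relations expressed by the identity
$$\Big(\sum_a x_ae_a\Big)^2=Q(x).$$
We need three facts, all valid in any characteristic (see \cite[Ch. IV]{Kn} for the general theory).

\begin{enumerate}
\item[(i)] If $A$ is ordered, the $2^{|A|}$ strictly increasing monomials in the $e_a$ form a basis, and the structure constants are polynomials in the coefficients of $Q$.
In particular, if $Q_1$ and $Q_2$ involve disjoint sets of variables, then $\Cl(Q_1+Q_2)$ is a free left module over each $\Cl(Q_i)$.
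\item[(ii)] If $v=\sum c_ae_a\neq 0$ and $v^2=0$, then left multiplication by $v$ has kernel equal to its image.
Indeed, contraction with a linear form taking the value $1$ on $v$ is an operator $\iota$ with $\iota(vy)+v\iota(y)=y$.
\item[(iii)] There is a nondegenerate bilinear form on $\Cl(Q)$ for which left multiplication by each $e_a$ is self-adjoint.
Namely, take the coefficient of the longest monomial in $\overline y\,y'$, where the bar is the anti-automorphism fixing the $e_a$.
This form vanishes on two monomials of total length $<|A|$, and in total length $|A|$ it is nonzero exactly on complementary monomials.
\end{enumerate}

Given a family $s=(s_a)_{a\in A}$ of elements of a commutative $\Bbbk$-algebra, we define
$$\beta(s,Q):=2^{-|A|}\dim\Big\{(f_b)\in\Cl(Q)^A\ :\ \sum_{a,b\in A}s_as_b\otimes e_af_b=0\Big\}.$$
Clearly $\beta(s,Q)\leq|A|$. By (i), this number is the normalized dimension of the solution space of a linear system whose coefficients depend polynomially on $Q$.
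We will often use {\em semicontinuity}: if the coefficients of a linear system in finitely many unknowns are regular functions of a parameter $\tau$ near $0$, then the solution space for general $\tau$ is no larger than for $\tau=0$.

\begin{proposition}\label{spinor}
Suppose that $p_g>0$. Let $s$ be a basis of $H^0(K)$ and let $Q$ be a quadratic form such that $Q(s)=0$ in $H^0(2K)$. Then
$$4\chi-K^2\leq 16\,\beta(s,Q).$$
\end{proposition}
\noindent{\bf Proof:}
Write $|K|=|M|+Z$, where $Z$ is the fixed part. Let $\rho:\widetilde S\to S$ be a sequence of blow-ups resolving the base points of $|M|$, let $E_i$ be the total transforms of the exceptional curves, and put $E=\sum E_i$. Then
$$K_{\widetilde S}=\rho^*K+E,\qquad L:=\rho^*M-\sum m_iE_i\quad(m_i\geq 0),$$
and the $s_a$ can be viewed as sections generating $L$.

Left multiplication by $D=\sum s_a\otimes e_a$ gives a complex of vector bundles
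$$\cdots\longrightarrow\mc O(-L)\otimes\Cl(Q)\longrightarrow\mc O\otimes\Cl(Q)\longrightarrow\mc O(L)\otimes\Cl(Q)\longrightarrow\cdots$$
on $\widetilde S$, because $D^2=Q(s)=0$. By (ii) it is exact at every point.
So the image $\mc S$ of $D$ in $\mc O(L)\otimes\Cl(Q)$ is a vector bundle of rank $r=2^{p_g-1}$, and there is an exact sequence
$$0\longrightarrow\mc S(-L)\longrightarrow\mc O\otimes\Cl(Q)\longrightarrow\mc S\longrightarrow 0.$$
Hence $\ch(\mc S)=2r/(1+e^{-L})$, that is, $c_1(\mc S)=rL/2$ and $\ch_2(\mc S)=0$ numerically.
Since $\mc S$ is the cokernel of $D$, its dual is the kernel of the transpose of $D$. By (iii) this gives $\mc S^*\cong\mc S(-L)$.

We have $E^2=K_{\widetilde S}E$, $LE=\sum m_i$ and $K_{\widetilde S}L=KM+\sum m_i$. By Riemann--Roch,
\begin{align*}
\frac{\chi(\mc S(E))}{r}&=\chi+\frac{E^2+LE}{2}-\frac12K_{\widetilde S}\Big(E+\frac L2\Big)\\
&=\chi-\frac{KM}{4}+\frac14\sum m_i\ \geq\ \chi-\frac{K^2}{4},
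\end{align*}
because $KZ\geq 0$.

The kernel of $D$ on $H^0(K)\otimes\Cl(Q)$ has dimension $2r\beta(s,Q)$.
The divisor $K_{\widetilde S}-L-E$ is effective, so $H^0(L+E)$ embeds in $H^0(K_{\widetilde S})=H^0(K)$. Therefore
$$h^0(\mc S(E))\leq 2r\beta(s,Q).$$
By Serre duality,
$$h^2(\mc S(E))=h^0(\mc S(-L)\otimes\rho^*K)=2r\beta(s,Q).$$
Thus $\chi(\mc S(E))\leq 4r\beta(s,Q)$, which gives the inequality. \Qed

\section{Choice of quadric}\label{CQ}

In this section $A$ is a finite subset of $\m Z^2$, and $z^A$ is the family of Laurent monomials $z^a=z_1^{a_1}z_2^{a_2}$, $a\in A$.
The equations which define $\beta(z^A,Q)$ are
\begin{equation}\label{system}
\sum_{a+b=u}e_af_b=0,\qquad u\in\m Z^2.
\end{equation}

Give the monomial $x_ax_b$ the weight $a+b\in\m Z^2$.
A {\em configuration} is a pair $(A,J)$, where $J$ is a vector space of quadratic forms in the $x_a$, graded by weight, such that $Q(z^A)=0$ for all $Q\in J$. We put
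$$\beta(A,J):=\min_{Q\in J}\beta(z^A,Q),$$
and we denote by $c(A,J)$ the codimension of $J$ in the space of all quadratic forms in the $x_a$.
A subset $A'\subset A$ inherits a configuration, given by the forms of $J$ which involve only the variables of $A'$. We write $\beta(A')$ and $c(A')$ for its invariants.

\begin{lemma}\label{cut}
Suppose that a line disjoint from $A$ divides $A$ into $A_1$ and $A_2$. Then
$$c(A_1)+c(A_2)\leq c(A)\qquad\text{and}\qquad\beta(A)\leq\beta(A_1)+\beta(A_2).$$
\end{lemma}
\noindent{\bf Proof:}
The first inequality holds because $J$ is graded and the sets of weights $A_1+A_1$ and $A_2+A_2$ are disjoint.

Choose an affine function $\ell$ with integer coefficients which is negative on $A_1$ and positive on $A_2$, and let $\psi=\max(\ell,0)$.
Let $Q_i$ be a form which computes $\beta(A_i)$. For $\tau\in\Bbbk^*$, put
$$Q_\tau=Q_1(x_a)+Q_2(\tau^{\psi(a)}x_a).$$
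This form lies in $J$, since $J$ is graded and $\psi$ is affine on $A_2$.
The substitution $e_a\mapsto\tau^{\psi(a)}e_a$ identifies $\Cl(Q_\tau)$ with $\Cl(Q_1+Q_2)$.
If we also replace $f_b$ by $\tau^{\psi(b)}f_b$, the system (\ref{system}) for $Q_\tau$ becomes
$$\sum_{a+b=u}\tau^{\psi(a)+\psi(b)-2\psi(u/2)}\,e_af_b=0,\qquad u\in\m Z^2.$$
The exponent is zero if $a$ and $b$ lie on the same side of the line, and it is a positive integer otherwise.
At $\tau=0$ we get the direct sum of the systems for $(A_1,Q_1)$ and $(A_2,Q_2)$, with unknowns in $\Cl(Q_1+Q_2)$.
We conclude by (i) and semicontinuity. \Qed

\begin{lemma}\label{shell}
Let $o\in\frac12\m Z^2$. Suppose that $o\pm a,\ o\pm b_1,\ldots,o\pm b_m$ are distinct points of $A$ and that $J$ contains a form
$$Q=x_{o+a}x_{o-a}-\sum_j\lambda_jx_{o+b_j}x_{o-b_j}.$$
Then $\beta(A)$ is at most the number of points $y\in A$ such that $y\pm a\pm b_j\in A$ for some $j$ and some choice of signs.
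\end{lemma}
\noindent{\bf Proof:}
Multiplying by $\tau$ all the generators other than the $e_{o\pm a}$ and $e_{o\pm b_j}$ is an automorphism of $\Cl(Q)$.
So, by semicontinuity, we get an upper bound for $\beta(z^A,Q)$ by deleting those generators from (\ref{system}).
For $f=\sum_{y\in A}z^yf_y$, the remaining system is $(D_1+D_2)f=0$, where
$$D_1=z^ae_{o+a}+z^{-a}e_{o-a},\qquad D_2=\sum_j\big(z^{b_j}e_{o+b_j}+z^{-b_j}e_{o-b_j}\big).$$
Since $D_1^2=1$, a solution satisfies $f=-D_1D_2f$.
Thus $f_y=0$ unless $y$ is one of the points in the statement. \Qed

The next lemma finds a region where such a form is available and has very small $\beta$.
By an {\em $n$-square} we mean an integral translate of $\{0,\ldots,n-1\}^2$.

\begin{lemma}\label{polygon}
Given $0<\delta\leq 1$ and $\theta>0$, there are constants $\kappa>0$, $C$ and $n_0$, depending only on $\delta$ and $\theta$, with the following property.
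Let $(A,J)$ be a configuration contained in an $n$-square, $n\geq n_0$, with
$$|A|\geq\delta n^2\qquad\text{and}\qquad c(A)\leq n^2/\theta.$$
Then there is a closed convex polygon $\Pi$, with at most $2C+2$ vertices, all in $A$, such that
$$\area(\Pi)\geq\kappa n^2\qquad\text{and}\qquad\beta(A\cap\Pi)\leq\delta\area(\Pi).$$
\end{lemma}
\noindent{\bf Proof:}
Put $C=\lceil 2/(\theta\delta^2)\rceil$ and $\gamma=\delta^2/(16C)$, and fix a positive integer $t$ such that
$$\nu:=\frac{60}{\delta\gamma t}\leq\frac{\delta}{12}.$$
We assume that $n$ is large with respect to these numbers. We use repeatedly that the number of lattice points in a convex set of diameter $d$ differs from its area by $O(d+1)$.

{\em Choice of the centre.}
For $u\in\m Z^2$, let $T_u=\{a: u/2\pm a\in A\}$, and let $c_u$ be the codimension of $J$ in weight $u$.
We have $\sum|T_u|=|A|^2\geq\delta^2n^4$ and $|T_u|\leq n^2$, and at most $4n^2$ of the sets $T_u$ are nonempty.
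Hence $|T_u|\geq\delta^2n^2/8$ for at least $\delta^2n^2/2$ values of $u$.
Since $\sum c_u\leq n^2/\theta$, one of these values has $c_u\leq C$.

Fix this $u$, and put $o=u/2$ and $T=T_u$. For $a\in T$, let $v_a$ be the class of $x_{o+a}x_{o-a}$ modulo $J$.
These vectors lie in a space of dimension $\leq C$. They are nonzero, because $J$ contains no monomial.

{\em Choice of the scale.}
The set $T$ is contained in $[-n/2,n/2)^2$. For $i=0,\ldots,C$, divide this square into half-open square cells of side $n/t^i$, the cells of {\em level} $i$.
Call a cell of level $<C$ and side $d$ {\em poor} if it contains fewer than $\gamma d^2$ points of $T$.
Fewer than $C\gamma n^2=\delta^2n^2/16$ points of $T$ lie in poor cells, and fewer than $\delta^2n^2/16$ have Euclidean length $<\delta n/8$.
So there is a point $b\in T$ which lies in no poor cell and satisfies $|b|\geq\delta n/8$.

Let $V_i$ be the span of the vectors $v_a$, where $a$ runs through the points of $T$ in the cell of level $i$ containing $b$.
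Since $V_0\supset\cdots\supset V_C\neq 0$ and $\dim V_0\leq C$, we have $V_i=V_{i+1}$ for some $i<C$. Put $d=n/t^i$.

In the cell of level $i$ containing $b$, the points at distance $<\gamma d/4$ from the line $\m Rb$ form a convex set of area $\leq\gamma d^2/\sqrt2$.
This cell is not poor, so it contains a point $a\in T$ at distance $\geq\gamma d/4$ from $\m Rb$.
As $v_a\in V_i=V_{i+1}$, we can write
\begin{equation}\label{relation}
v_a=\sum_{j=1}^m\lambda_jv_{b_j},
\end{equation}
where $m\leq C$ and $b_1=b,b_2,\ldots,b_m$ are distinct points of $T$ with $|b_j-b|\leq\sqrt2\,d/t$.

{\em The polygon.}
Let $P$ be the parallelogram with vertices $\pm a,\pm b$, and let $\|\cdot\|$ be the norm with unit ball $P$.
We have $|\det(a,b)|\geq|b|\gamma d/4$ and $|a|\leq n\leq 8|b|/\delta$. Hence, for every $y\in\m R^2$,
$$\|y\|=\frac{|\det(y,b)|+|\det(a,y)|}{|\det(a,b)|}\leq\frac{36\,|y|}{\delta\gamma d}.$$
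It follows that $\|b_j-b\|\leq\nu$. In particular the points $\pm a,\pm b_j$ are distinct.

Let $\Pi$ be the convex hull of the points $o\pm a$, $o\pm b_j$. Then
$$P\subset\Pi-o\subset(1+\nu)P,\qquad\area(P)=2|\det(a,b)|\geq\kappa n^2,$$
where $\kappa=\delta\gamma/(16t^C)$.
We have $\|\pm a\pm b_j\|\geq 2-\nu$. So if $y$ and $y\pm a\pm b_j$ both lie in $\Pi$, then $1-2\nu\leq\|y-o\|\leq 1+\nu$.
By (\ref{relation}) we can apply Lemma \ref{shell} to $A\cap\Pi$, and we get
$$\beta(A\cap\Pi)\leq 6\nu\area(P)+O(n)\leq\frac\delta2\area(\Pi)+O(n).$$
For large $n$ this is at most $\delta\area(\Pi)$. \Qed

\begin{proposition}\label{square}
For each $\theta>0$ there is a positive integer $n$, independent of $\Bbbk$, such that every configuration contained in an $n$-square satisfies
$$\beta(A)\leq\theta\,\big(c(A)+n^2\big).$$
\end{proposition}
\noindent{\bf Proof:}
Let $\sigma_n$ be the maximum of $(\beta(A)-\theta c(A))/n^2$, taken over all ground fields and all configurations contained in an $n$-square.
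Only finitely many values occur, and $0\leq\sigma_n\leq 1$.
It suffices to show that $\sigma:=\limsup\sigma_n$ is zero.

Suppose that $\sigma>0$, and put $\delta=\sigma/2$.
Let $n\to\infty$ along a sequence with $\sigma_n\to\sigma$, and let $(A,J)$ attain $\sigma_n$.
For large $n$ we have $|A|\geq\beta(A)\geq\delta n^2$ and $\theta c(A)\leq\beta(A)\leq n^2$, so Lemma \ref{polygon} gives a polygon $\Pi$.

We separate $A\cap\Pi$ from the rest of $A$ by cutting successively along the lines which bound $\Pi$, each moved slightly outwards.
Then we cut the outer pieces along a grid of mesh $l=\lfloor\sqrt n\rfloor$ whose lines have half-integer coordinates.
At most $(n^2-\area(\Pi))/l^2$ of the resulting regions are whole grid squares contained in the original square.
The part $A'$ of $A$ in such a grid square satisfies $\beta(A')\leq\theta c(A')+\sigma_ll^2$.
The other outer regions lie along a bounded number of lines, so together they contain $O(nl)$ lattice points. For them we use $\beta(A')\leq|A'|$.

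Lemma \ref{cut} now gives
$$\sigma_nn^2=\beta(A)-\theta c(A)\leq\delta\area(\Pi)+\sigma_l\big(n^2-\area(\Pi)\big)+O(nl).$$
Since $\sigma_l\leq\sigma+o(1)$ and $\area(\Pi)\geq\kappa n^2$, in the limit we obtain $\sigma\leq\sigma-\kappa\sigma/2$, a contradiction. \Qed

\section{Bound for the genus}\label{BG}

For $x\in S$, let $\mu(x)$ be the largest multiplicity at $x$ of a canonical curve. The following inequality is the key to our results.

\begin{proposition}\label{mainprop}
Let $\theta$ and $n$ be as in Proposition \ref{square}, and suppose that $\chi\geq 2$. Then, for every $x\in S$,
$$4\chi-K^2\leq 16\,\theta\Big(\frac32K^2+\chi+6n\mu(x)+7n^2\Big).$$
\end{proposition}
\noindent{\bf Proof:}
Write $\mu=\mu(x)$. Choose local parameters $z_1,z_2$ at $x$ and a local generator of $K$, so that sections become power series.
Order the monomials by total degree and then by the exponent of $z_2$.
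Let $A$ be the set of exponents of the lowest monomials of the nonzero elements of $H^0(K)$.
Then $H^0(K)$ has a basis
$$s_a=z^a+\text{higher terms},\qquad a\in A.$$

The convex hull $\Delta$ of $A$ lies in the triangle $a_1,a_2\geq 0$, $a_1+a_2\leq\mu$, so its perimeter is at most $4\mu$.
Up to the unimodular change $a\mapsto(a_1+a_2,a_2)$, the lowest exponent is the valuation defined by a flag on the blow-up of $S$ at $x$.
The Okounkov body of a nef and big divisor $H$ on a surface has area $H^2/2$, for any flag and in any characteristic (\cite[Thm. A]{LM}, \cite{KK}).
Hence $\area(\Delta)\leq K^2/2$.

Fix an integer $N>2\mu$, put $w(a)=Na_1+(N+1)a_2$, and define
$$s_a^\tau=\tau^{-w(a)}s_a(\tau^Nz_1,\tau^{N+1}z_2).$$
The coefficients of this series are polynomials in $\tau$, and $s_a^0=z^a$.
For $\tau\neq 0$, let $J_\tau$ be the space of quadratic forms $Q$ with $Q(s^\tau)=0$. It is obtained from $J_1$ by rescaling each $x_a$ by $\tau^{w(a)}$.
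Let $J$ be the limit of $J_\tau$ in the Grassmannian as $\tau\to 0$.

The elements of $J$ vanish on $z^A$, and $J$ is invariant under the rescaling.
Since $w$ is injective on $A+A$, the space $J$ is graded by weight. Thus $(A,J)$ is a configuration.
By Ekedahl's theorem \cite[Thm. II.1.7]{Ek}, $H^1(-K)=0$ when $\chi\geq 2$. Therefore
$$c(A,J)\leq h^0(2K)=K^2+\chi.$$

Now cut the plane along a grid of mesh $n$ with half-integer coordinates.
The grid squares which meet $\Delta$ lie within distance $\sqrt2\,n$ of $\Delta$, so their total area is at most $K^2/2+6n\mu+7n^2$.
By Lemma \ref{cut} and Proposition \ref{square}, there is a form $Q\in J$ with
$$\beta(z^A,Q)\leq\theta\Big(K^2+\chi+\frac{K^2}2+6n\mu+7n^2\Big).$$

Choose $Q_\tau\in J_\tau$, depending regularly on $\tau$ near $0$, with $Q_0=Q$.
By semicontinuity, $\beta(s^\tau,Q_\tau)\leq\beta(z^A,Q)$ for general $\tau\neq 0$.
After a change of local parameters, $s^\tau$ is a basis of $H^0(K)$, and $Q_\tau$ is a relation among its elements.
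So Proposition \ref{spinor} applies and gives the result. \Qed

Next we pass from large multiplicities to a fibration.
We cannot differentiate a family of singular curves, so we count instead the conditions that these curves impose on $|K|$.

\begin{lemma}\label{fibration}
Let $n$ be a positive integer. Suppose that $K^2<4\chi$, $\chi\geq 10^6n^6$ and $\mu(x)\geq\chi/n$ for all $x\in S$.
Then the conclusion b) of Proposition \ref{thm2} holds.
\end{lemma}
\noindent{\bf Proof:}
Let $x\in S$, and take a canonical curve of multiplicity $\geq\chi/n$ at $x$.
Since $K$ is nef and $K^2<4\chi$, this curve has an integral component $\Gamma_x$ through $x$ with
$$K\Gamma_x<4n\mult_x\Gamma_x.$$
Every canonical curve of multiplicity $\geq 4n$ at $x$ must contain $\Gamma_x$.
So $\Gamma_x$ imposes at most $2n(4n+1)\leq 10n^2$ conditions on $H^0(K)$.

The curves $\Gamma_x$ cover $S$, so there are infinitely many of them. Put
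$$m=\Big\lfloor\frac{p_g-1}{10n^2}\Big\rfloor\geq\frac{\chi}{20n^2},\qquad d=80n^2.$$
Any $m$ of these curves are contained in a canonical curve, so their degrees with respect to $K$ add up to at most $K^2<md$.
Hence all but finitely many of them satisfy $K\Gamma_x\leq d$.
Only finitely many integral curves are orthogonal to $K$, so we also get
\begin{equation}\label{large}
K^2\geq m>2d^2.
\end{equation}

An integral curve with $0\leq K\Gamma\leq d$ has $\Gamma^2\geq-d-2$ by adjunction. By the Hodge index theorem, such curves lie in finitely many numerical classes.
So one class contains infinitely many of them. This class satisfies $0\leq\Gamma^2\leq d^2/K^2<1$. Thus $\Gamma^2=0$, and the integral curves in the class are pairwise disjoint.

These integral curves are parametrized by an open subset of a Hilbert scheme of finite type. It has infinitely many points, so it contains an integral curve $T$.
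The total space $\mc C$ of the family over $T$ is integral, and $\mc C\to S$ is injective on points.
Hence $\Bbbk(\mc C)$ is purely inseparable over $\Bbbk(S)$.
A suitable $p^e$-th power of a nonconstant function on $T$ is then a nonconstant rational function on $S$, which is constant on the general member $\Gamma$ of the family.

Let $H$ be the class of the pencil without fixed part defined by this function.
The members of the family are disjoint, so the general one avoids the base points of the pencil, and $H\Gamma=0$.
By the Hodge index theorem $H^2=0$, so the pencil has no base points.
Its Stein factorization is a fibration with general fibre $F=\Gamma$, of genus $KF/2+1\leq 40n^2+1$.

Finally, let $\Gamma'$ be an integral curve with $\Gamma'^2\geq 0$ and $K\Gamma'\leq d$.
If $\Gamma'F>0$, then $(\Gamma'+F)^2\geq 2$, and the Hodge index theorem gives $2K^2\leq 4d^2$. This contradicts (\ref{large}). \Qed

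The optimal slopes come from the relative Noether inequality of Yuan and Zhang \cite{YZ}.
We include a proof of the form we need, by the method of Xiao \cite{Xi1}, to make clear that singular general fibres are allowed.

\begin{lemma}\label{slope}
If $S$ has a fibration of genus $h$, then $h\geq 2$ and
$$K^2\geq\frac{4(h-1)}{h}\,(p_g-h).$$
\end{lemma}
\noindent{\bf Proof:}
Let $F$ be an integral fibre. Then $2h-2=KF>0$ by the Hodge index theorem.
For $i\geq 0$, let $r_i\leq h$ be the rank of the restriction map $H^0(K-iF)\to H^0(\omega_F)$. Thus $p_g=\sum r_i$.

Let $1\leq r\leq h+1$. If $r_i\geq r$ for some $i$, let $i_r$ be the largest such $i$, and let $N_r$ and $Z_r$ be the moving and fixed parts of $|K-i_rF|$.
Otherwise put $i_r=0$, $N_r=K$ and $Z_r=0$. Then
$$p_g\leq\sum_{r=1}^h(i_r+1).$$
Each $N_r$ is nef, and $F$ is not a component of $Z_r$.
Clifford's theorem on the integral Gorenstein curve $F$ gives $N_rF\geq 2r-2$ for $r\leq h$. Also $N_{h+1}=K$.

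For $r<r'$ we have $Z_{r'}\leq Z_r+(i_r-i_{r'})F$, hence $Z_{r'}\leq Z_r$.
So $N_{r'}-N_r-(i_r-i_{r'})F$ is linearly equivalent to an effective divisor, and
$$N_{r'}^2-N_r^2\geq(i_r-i_{r'})(N_r+N_{r'})F.$$
Summing along the sequences $(1,2,\ldots,h+1)$ and $(1,h,h+1)$, we get respectively
$$K^2\geq 4\sum_{r=1}^hi_r-2(i_1+i_h)\qquad\text{and}\qquad K^2\geq(2h-2)(i_1+i_h).$$
Therefore $\frac{h}{h-1}K^2\geq 4\sum i_r\geq 4(p_g-h)$. \Qed

\section{Proof of main results}\label{PT}

\noindent{\bf Proof of Proposition \ref{thm2}:}\newline
Let $n$ be the integer given by Proposition \ref{square} for $\theta=\eps/224$.
Since $K^2\leq(4-\eps)\chi$, Proposition \ref{mainprop} gives
$$\eps\chi\leq\frac{\eps}{14}\big(7\chi+6n\mu(x)+7n^2\big)$$
for every $x\in S$. Hence $6n\mu(x)\geq 7\chi-7n^2\geq 6\chi$, which is a).
Part b) now follows from Lemma \ref{fibration}. \Qed

\noindent{\bf Proof of Theorem \ref{thm1}:}\newline
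Let $n$ be the integer of Proposition \ref{thm2} for $\eps=4/(g+1)$, and put $b_g=4\cdot 10^6n^6$.
If $K^2\leq\frac{4g}{g+1}\chi-b_g$, then $\chi\geq 10^6n^6$, because $K^2>0$.
So $S$ has a fibration of genus $h\leq 40n^2+1$.

Suppose that $h\geq g+1$. By Lemma \ref{slope},
$$K^2\geq\frac{4(h-1)}h(\chi-1-h)\geq\frac{4g}{g+1}\chi-4(h+1)>\frac{4g}{g+1}\chi-b_g,$$
against the hypothesis. Hence $h\leq g$. \Qed

\noindent{\bf Proof of Theorem \ref{thm3}:}\newline
Fix $\eps>0$ with $K^2\leq(4-\eps)\chi$, and let $n$ be as in Proposition \ref{thm2}.
An \'etale cover of $S$ is minimal of general type, and its invariants $K^2$ and $\chi$ are those of $S$ multiplied by the degree.
So if $|\pi_1(S)|\cdot\chi\geq 10^6n^6$, then Proposition \ref{thm2} applies to some Galois \'etale cover $X\to S$, and to all the \'etale covers of $X$.
Let $f:X\to C$ be the resulting fibration.

\medskip
b) The last assertion of Proposition \ref{thm2} shows that the Galois group $G$ of $X\to S$ preserves $f$.
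Thus $f$ induces a morphism $S\to C/G$.
The general fibre of its Stein factorization is the image of a fibre of $f$, so it has genus $\leq 40n^2+1$.
We can therefore take $c=10^6n^6$.

\medskip
a) Consider the \'etale covers $Y\to X$ which are Galois over $S$, and let $f_Y:Y\to B_Y$ be the fibration given by Proposition \ref{thm2}.
The image $\Gamma\subset X$ of a general fibre of $f_Y$ moves in an algebraic family, so $\Gamma^2\geq 0$. Moreover $K_X\Gamma\leq 80n^2$.
Hence $\Gamma$ is a fibre of $f$, and $Y\to B_Y\to C$ is the Stein factorization of $Y\to C$.
The Galois group of $Y\to X$ acts on $\Bbbk(B_Y)$ with fixed field $\Bbbk(B_Y)\cap\Bbbk(X)=\Bbbk(C)$.
So $B_Y\to C$ is a Galois cover, possibly wildly ramified.

Let $e_b(Y)$ be its ramification index over $b\in C$, and let
$$h(Y)=\deg(Y/X)/\deg(B_Y/C)$$
be the degree of a general fibre of $f_Y$ over its image in $X$. Comparing canonical degrees, we get $h(Y)\leq 40n^2$.
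The pull-back to $Y$ of the fibre $f^*(b)$ is divisible by $e_b(Y)$.
Since $Y\to X$ is \'etale, $e_b(Y)$ divides the multiplicity of each component of $f^*(b)$.
Only finitely many fibres of $f$ are nonreduced. It follows that the integer
$$h(Y)\prod_{b\in C}e_b(Y)$$
is bounded independently of $Y$. Choose $Y$ so that it is maximal.

Let $Y'\to Y$ be an \'etale cover which is Galois over $S$.
Then $h(Y')\geq h(Y)$ and $e_b(Y')\geq e_b(Y)$ for all $b$, so all these inequalities are equalities.
Hence the separable cover $B_{Y'}\to B_Y$ is \'etale and has the same degree as $Y'\to Y$.
The surface $Y\times_{B_Y}B_{Y'}$ is connected, because $f_Y$ has connected fibres. Therefore
$$Y'\cong Y\times_{B_Y}B_{Y'}.$$
Every \'etale cover of $Y$ is dominated by such a $Y'$, so $\pi_1(Y)\to\pi_1(B_Y)$ is injective.
It is also surjective, again because $f_Y$ has connected fibres.
Finally $g(B_Y)\geq 1$, since $\pi_1(Y)$ is infinite. \Qed

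\end{document}
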